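\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddc}{dd^c}
\newcommand{\tM}{\widetilde M}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\tV}{d\widetilde V}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theoremintro}{Theorem}
\newtheorem*{corollaryintro*}{Corollary}
\numberwithin{equation}{section}

\title{Hyperk\"ahler Metrics on Scale-Invariant Integrable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli space of Higgs bundles is a complex symplectic variety with a proper Lagrangian fibration and a $\C^*$-action that scales the symplectic form. Its hyperk\"ahler metric comes from gauge theory. We prove that the complex-geometric data alone suffice to produce such a metric: every scale-invariant algebraic integrable system with symplectic singularities carries a hyperk\"ahler metric in each K\"ahler class. The metric has locally bounded potentials, is asymptotically semi-flat, and is complete if the total space is smooth. In particular, the symplectic resolutions of the moduli spaces of rank two Higgs bundles in genus two are complete hyperk\"ahler manifolds.
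\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed Riemann surface of genus at least two. Hitchin \cite{Hit1} constructed the moduli space of Higgs bundles on $X$ as a hyperk\"ahler quotient of an infinite-dimensional affine space. In degree zero and rank at least two, this quotient is singular. Extending work of Mayrand \cite{May}, Fan \cite{Fan} proved that its orbit type strata are hyperk\"ahler and that their complex symplectic forms fit together into a Poisson structure. In these results the metric comes first, and the complex symplectic geometry is deduced from it. On a compact K\"ahler manifold one can also go the other way, since Yau's theorem \cite{Yau} and the Bochner formula turn a complex symplectic form into a hyperk\"ahler metric. These tools do not apply to the non-compact spaces of Higgs bundle theory, and gauge theory gives no metric on a space such as a symplectic resolution of the moduli space.

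In this paper we prove an existence theorem that uses only the complex geometry. By a \emph{scale-invariant integrable system} we mean the following data.
\begin{enumerate}
\item A normal quasi-projective variety $M$ of dimension $2n$ with an algebraic symplectic form $\Omega$ on its smooth locus $M_\reg$. We require that $\Omega$ extend holomorphically to a resolution, so that $M$ has symplectic singularities \cite{Bea}.
\item A projective surjective morphism $\pi\colon M\to B=\C^n$ whose general fiber is a connected Lagrangian submanifold of $M_\reg$.
\item A $\C^*$-action on $M$ with $\lambda^*\Omega=\lambda^k\Omega$ for some $k>0$, such that $\pi$ is equivariant for a linear action on $B$ with positive weights.
\end{enumerate}
The basic example is the Hitchin fibration \cite{Hit2}. Such systems also describe the Coulomb branches of four-dimensional $N=2$ superconformal field theories (see \cite{DW,Fre}). The work of Seiberg and Witten \cite{SW} on compactification to three dimensions predicts that their total spaces are hyperk\"ahler, and Gaiotto, Moore and Neitzke \cite{GMN} proposed a twistor description of the metric. Existence is known for gauge-theoretic moduli spaces, including parabolic and wild ones \cite{Hit1,Kon,BB}. In complex dimension two, Hein \cite{Hei} constructed complete hyperk\"ahler metrics on the complement of a fiber in a rational elliptic surface, without assuming any symmetry. We know of no general existence result in higher dimensions.

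A K\"ahler form on $M$ is one that is locally the restriction of a K\"ahler form under an embedding into a smooth space. Averaging over $S^1\subset\C^*$ makes it invariant and does not change its class. Our main result is the following.

\begin{theoremintro}\label{thm:main}
Let $(M,\Omega,\pi)$ be a scale-invariant integrable system and $\omega_0$ an $S^1$-invariant K\"ahler form on $M$. There is an $S^1$-invariant function $\varphi$, smooth on $M_\reg$ and locally bounded on $M$, such that
\[
\omega_1=\omega_0+\ddc\varphi,\qquad \omega_2+i\omega_3=2\Omega
\]
is a hyperk\"ahler structure on $M_\reg$. Every bounded subset of $M_\reg$ is relatively compact in $M$. In particular, the metric is complete if $M$ is smooth.
\end{theoremintro}

The factor $2$ is only a convention, since $\Omega$ may be rescaled. We can also describe the metric at infinity. Let $B^\circ\subset B$ be a Zariski open set over which $\pi$ is a smooth family of tori. The class of $\omega_0$ determines a special K\"ahler metric $\ddc K$ on $B^\circ$, with a homogeneous potential $K$. Let $\omega_\flat$ be a form that is flat on these tori and differs from $\omega_0$ by a $\ddc$-exact form. Let $\gamma_s$ be the real scaling flow, normalized by $K\circ\gamma_s=e^sK$. These objects, and the normalization of moment maps, are described in Section~\ref{sec:prelim}.

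\begin{theoremintro}\label{thm:asymp}
The metric in Theorem~\ref{thm:main} can be chosen with the following properties, where $\mu$ is the moment map of the circle action for $\omega_1$.
\begin{enumerate}
\item $\mu/K\to1$ as $K\to\infty$, and $|d\mu|^2\leq C(1+K)$.
\item As $t\to0$, the eigenvalues of $t\,\gamma_{-\log t}^*\omega_1$ relative to the semi-flat form $t\omega_\flat+\ddc K$ tend to $1$ in $L^1$ over every compact subset of $B^\circ$.
\item If $M$ is smooth, then it is a Stein manifold in the complex structure associated with $\omega_2$.
\end{enumerate}
\end{theoremintro}

Thus a smooth scale-invariant integrable system always has a Stein partner, which plays the role of the character variety. For Hitchin's metric, much sharper forms of (2) are known (see \cite{Moc}).

Theorem~\ref{thm:main} applies to every equivariant projective crepant partial resolution of a system. Suppose that $X$ has genus two. Consider the moduli space of rank two Higgs bundles of degree zero, and the moduli space of $SL_2(\C)$-Higgs bundles. In both cases, blowing up the reduced singular locus gives a symplectic resolution \cite{LS,Tir,FM}. These resolutions are the non-compact counterparts of O'Grady's manifolds of dimensions ten and six. The blow-up is $\C^*$-equivariant and does not change the general Hitchin fiber, so we obtain the following.

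\begin{corollaryintro*}
The symplectic resolutions of the moduli spaces of degree zero $GL_2(\C)$- and $SL_2(\C)$-Higgs bundles on a genus two curve admit complete hyperk\"ahler metrics in every K\"ahler class.
\end{corollaryintro*}

To prove Theorem~\ref{thm:main}, we solve the Calabi--Yau equation on larger and larger domains. After rescaling, this is a Dirichlet problem on a fixed domain whose fibers collapse, as in the compact setting of \cite{GW,Tos,GTZ}. We show in Section~\ref{sec:dirichlet} that the potentials converge to $K$, and that the Ricci-flat metrics become uniformly close to being hyperk\"ahler, even along the singular fibers. We never need a model for the metric near these fibers.

The main difficulty is that an error that is small on the largest scale may be enormous on a fixed compact set. The Calabi--Yau equation alone does not prevent the solutions from drifting as the scale decreases, but the hyperk\"ahler condition does. It makes the radial derivative of the fiberwise average of $\mu$ a cohomological quantity, namely $K$. In Section~\ref{sec:scale}, we deduce that closeness to $K$ on one scale implies better closeness on the next. In Section~\ref{sec:proofs}, we iterate this down to a fixed scale and pass to the limit. Iteration by compactness is a familiar method in regularity theory (see \cite{CS} for K\"ahler metrics).

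The estimates behind both steps are proved in Section~\ref{sec:estimates}. The first adapts Pogorelov's interior estimate \cite{Pog} to the direction of the circle action. It shows that $\mu$ can be used as a cutoff function. The second is a local mean value inequality that is uniform under collapse. Its proof uses an auxiliary Monge--Amp\`ere equation, an idea of Chen and Cheng \cite{CC} that Guo, Phong and Sturm \cite{GPS} applied to such inequalities. To treat singularities we use standard methods for singular K\"ahler--Einstein metrics \cite{EGZ2,Pau}. We also use the fact, exploited by Guenancia \cite{Gue}, that exceptional divisors do not contribute to integrated Bochner formulas. The form of it that we need is proved in the Appendix.

We do not prove uniqueness, and so we do not identify our metric with Hitchin's when $M$ is a moduli space of Higgs bundles. Nor do we study the metric on the singular strata. Throughout, $\ddc=i\partial\bar\partial$, $\Delta=\tr_\omega\ddc$ and $\omega^{[m]}=\omega^m/m!$. The word invariant means $S^1$-invariant. Unless stated otherwise, a constant $C$ depends only on the system, on $\omega_0$ and on the choices fixed in Section~\ref{sec:prelim}.

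\section{Preliminaries}\label{sec:prelim}

In this section, we describe the geometry at infinity, set up the equation, and state the results on Monge--Amp\`ere equations that we will use.

\subsection{The scaling flow}
Let $p\colon\tM\to M$ be the functorial resolution. It is equivariant, projective, and an isomorphism over $M_\reg$. The preimage of the singular locus is the support of an effective divisor $E$ such that $-E$ is $p$-ample. We pull objects back to $\tM$ without changing notation, and identify $M_\reg$ with $\tM\setminus E$. If $M$ is smooth, then $E$ is empty.

Let $\xi$ be $1/k$ times the holomorphic vector field generating the action, so that $L_\xi\Omega=\Omega$. Let $\gamma_s$ be the action of $e^{s/2k}$. If $f$ is real and invariant, then $\xi f$ is its derivative along $\gamma_s$. A \emph{moment map} for an invariant closed real $(1,1)$-form $\omega$ is a real function $\mu$ with $\iota_\xi\omega=i\bar\partial\mu$. It satisfies
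\[
\xi\mu=|\xi|_\omega^2,\qquad \frac{d}{ds}\gamma_s^*\omega=\ddc(\mu\circ\gamma_s).
\]
The form $\omega_0$ has a smooth moment map $\mu_0$ on $\tM$. Indeed, by the Bia{\l}ynicki-Birula decomposition, some component of the fixed locus attracts a dense Zariski open set, and hence its first homology surjects onto $H_1(\tM)$. The contraction of $\omega_0$ with the generator of $S^1$ is closed and vanishes on this component, so it is exact.

\subsection{The special K\"ahler potential}
Choose a nonzero weighted homogeneous polynomial $P$ such that, over $B^\circ=\{P\neq0\}$, the fibers $Z_b$ lie in $M_\reg$ and $\pi$ is a submersion. The Hamiltonian vector fields of the coordinates $b_i$ commute and trivialize $TZ_b$, so $Z_b$ is a complex torus. For $y\in T_bB$, the holomorphic $1$-form $\alpha_y=\Omega(\tilde y,\cdot)|_{Z_b}$ does not depend on the lift $\tilde y$ of $y$. For a holomorphic $1$-form $\alpha$ on $Z_b$, put
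\[
\|\alpha\|^2=\int_{Z_b}i\alpha\wedge\bar\alpha\wedge\omega_0^{[n-1]}\bigg/\int_{Z_b}\omega_0^{[n]}.
\]
This is the average of $|\alpha|^2$ for any K\"ahler metric on $Z_b$ in the class of $\omega_0$. Let $\theta=\iota_\xi\Omega$, and define $K(b)=\|\theta|_{Z_b}\|^2$.

\begin{lemma}\label{lem:K}
On $B^\circ$, the K\"ahler form $\ddc K$ gives $y$ the length $\|\alpha_y\|$. The function $K$ extends to a continuous invariant plurisubharmonic function on $B$. It is positive outside the origin, and $K\circ\gamma_s=e^sK$.
\end{lemma}

\begin{proof}
Since $d\theta=\Omega$, we have $\ddc(i\theta\wedge\bar\theta)=\Omega\wedge\bar\Omega$. Wedge this with $\omega_0^{[n-1]}$ and integrate along the fibers. Since $\Omega|_{Z_b}=0$, the first statement follows. The action preserves the class of $\omega_0$, so $K(\lambda\cdot b)=|\lambda|^{2k}K(b)$.

Resolve the rational map from $B$ to the Chow variety of a projective compactification of $\tM$. This gives a smooth proper modification $B'\to B$ over which the $Z_b$ extend to an analytic family of cycles in $\tM$. Integrals of smooth forms over such a family are continuous \cite{Bar}. Hence $K$ extends to a continuous, and therefore plurisubharmonic, function on $B'$. It is constant on the compact connected fibers of $B'\to B$, so it descends to $B$.

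By normality, the Hamiltonian field $H_i$ of $b_i$ is a derivation of $\mathcal O_M$. Hence $|H_i|_{\omega_0}$ is locally bounded on $M$. The field $H_i$ is tangent to the fibers, and $\theta(H_i)=\pm\xi b_i$ is a nonzero multiple of $b_i$. It follows that $K\geq c|b|^2$ on the unit ball, with $c>0$.
\end{proof}

In particular, the sets $M_R=\{K\leq R\}\subset\tM$ are compact. Fix a Euclidean ball in $B$ that is centered at the origin and contains $\{K\leq9\}$, and let $D\subset\tM$ be its preimage. The boundary of $D$ is smooth, because $\xi|b|^2>0$ there. We normalize $|P|\leq1$ on $\overline D$.

Let $s_E$ be the canonical section of $\mathcal O(E)$. For a suitable invariant metric on $\mathcal O(E)$ and a small $c>0$, the function $\ell=c\log|s_E|^2$ is nonpositive on $\overline D$, and
\[
\tom=\omega_0+\ddc\ell
\]
extends across $E$ to a K\"ahler form near $\overline D$. The function $\xi\ell$ is smooth, since $\xi$ is tangent to $E$. If $E$ is empty, we take $\ell=0$. Put $dV=\Omega^{[n]}\wedge\bar\Omega^{[n]}$, and let $\tV$ be a constant multiple of $\tom^{2n}$ with $dV\leq\tV$ on $\overline D$. The ratio $dV/\tV$ is the squared norm of a holomorphic section of a Hermitian line bundle, and it vanishes only on $E$.

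\subsection{The equation}
For $0<t\leq1$ and $0\leq\eps\leq t^2$, we consider invariant solutions of
\begin{equation}\label{eq:MA}
\omega=t\omega_0+\eps\tom+\ddc\varphi>0,\qquad \omega^{[2n]}=t^n(dV+\eps\,\tV).
\end{equation}
If $\eps>0$, a solution is required to be smooth, also along $E$. If $\eps=0$, it is required to be bounded, to be smooth outside $E$, and to satisfy
\begin{equation}\label{eq:exponent}
\tr_{\tom}\omega\leq C'e^{-N\ell}
\end{equation}
on $M_8$ for some $C'$ and $N$. We call $N$ an \emph{exponent} of the solution. Solutions with $\eps>0$ have exponent $0$, and they will only be used to construct the others. When $\eps=0$, pointwise statements refer to the complement of $E$, and we extend $\varphi$ across $E$ as a bounded $t\omega_0$-plurisubharmonic function. The moment map of a solution is
\[
\mu=t\mu_0+\eps(\mu_0+\xi\ell)+\xi\varphi.
\]

Given a K\"ahler form $\omega$ and a point, there is a unitary coframe in which $\Omega=\sum_{i=1}^n\sigma_i\,dz_{2i-1}\wedge dz_{2i}$ with $\sigma_i>0$. Define
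\[
h=\frac tn|\Omega|^2_\omega=\frac1n\sum_it\sigma_i^2.
\]
If $\omega$ solves \eqref{eq:MA} with $\eps=0$, then $\prod_it\sigma_i^2=1$. Hence $h\geq1$, and $h$ is close to $1$ exactly when all the $t\sigma_i^2$ are. Moreover $\omega$ is Ricci-flat, so the Bochner formula gives
\begin{equation}\label{eq:bochner}
\Delta|\Omega|^2=|\nabla\Omega|^2,\qquad\Delta\log h\geq0.
\end{equation}

Solutions with $\eps=0$ can be rescaled. The form $e^s\gamma_{-s}^*\omega$ solves \eqref{eq:MA} with parameter $e^st$ and potential
\begin{equation}\label{eq:rescale}
\varphi^s=e^s\Bigl(\varphi\circ\gamma_{-s}-t\int_0^s\mu_0\circ\gamma_{-r}\,dr\Bigr).
\end{equation}
The functions $\mu$, $|\xi|^2$ and $h$ become $e^s\mu\circ\gamma_{-s}$, $e^s|\xi|^2\circ\gamma_{-s}$ and $h\circ\gamma_{-s}$. For $s\geq0$ the exponent is preserved, because $\gamma_s$ is an automorphism of $(\tM,E)$. Since $e^sK\circ\gamma_{-s}=K$, we have
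\begin{equation}\label{eq:osc}
\osc_{M_8}(\varphi^{\log4}-K)\leq4\osc_{M_2}(\varphi-K)+Ct.
\end{equation}

Over $B^\circ$, choose a smooth function $\rho$ such that $\omega_\flat=\omega_0+\ddc\rho$ is flat on every fiber.

\begin{lemma}\label{lem:model}
Fix $a>0$ and a compact subset of $B^\circ$. Over this set and for small $t$, the form $t\omega_\flat+a\,\ddc K$ is K\"ahler, and its volume form is $a^nt^n(1+O(t))\,dV$. For $a=1$, it satisfies $h=1+O(t)$.
\end{lemma}

\begin{proof}
Split the tangent space into the vertical space and its $\omega_\flat$-orthogonal complement. The form is block diagonal, with blocks $t\omega_\flat$ and $a\,\ddc K+O(t)$. The form $\Omega$ vanishes on the vertical space and is bounded on the horizontal space. By Lemma~\ref{lem:K}, it pairs the two spaces unitarily with respect to $\omega_\flat$ and $\ddc K$. Both assertions follow.
\end{proof}

\subsection{Two results on Monge--Amp\`ere equations}
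The first result concerns the Dirichlet problem \cite{GL,Bou}. Let $(\overline D,\chi)$ be a compact K\"ahler manifold of dimension $m$ with smooth boundary, and let $dm$ be a smooth positive volume form. Suppose that $w$ is smooth, $\chi+\ddc w>0$ and $(\chi+\ddc w)^m\geq dm$. Then there is a unique smooth $\varphi$ with $\chi+\ddc\varphi>0$, $(\chi+\ddc\varphi)^m=dm$ and $\varphi=w$ on $\partial D$. Moreover, $\varphi\geq w$.

The second is the uniform estimate in degenerating classes \cite{DP,EGZ1}, in the form that follows from \cite[Theorem A]{GLu}. Let $(Y,\omega_Y)$ be a compact K\"ahler manifold of dimension $m$, and let $\chi\leq A\omega_Y$ be a K\"ahler form. Suppose that $\chi+\ddc\psi>0$, and that the probability measure $(\chi+\ddc\psi)^m/\int_Y\chi^m$ has density of $L^2(\omega_Y^m)$-norm at most $A$. Then $\osc\psi$ is bounded in terms of $(Y,\omega_Y)$ and $A$ only. We use this to construct barriers.

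\begin{lemma}\label{lem:barrier}
Let $t,\eps\in(0,1]$, and let $F\geq0$ be continuous on $\overline D$ with $\int_DF^2\,\tV\leq1$. There is a smooth function $\psi$ on $\overline D$ such that $|\psi|\leq C$ and
\[
t\omega_0+\eps\tom+\ddc\psi>0,\qquad(t\omega_0+\eps\tom+\ddc\psi)^{[2n]}\geq t^nF\,\tV.
\]
\end{lemma}

\begin{proof}
Let $Y$ be a smooth projective compactification of $\tM$ that maps to $\PP^n\supset B$ and to a projective closure of $M$. Let $\beta$ and $\omega'$ be the pullbacks of the Fubini--Study forms under these maps, and let $\omega_Y$ be a K\"ahler form. Scale so that $\omega'\leq\omega_0$ and $\omega_Y\leq\tom$ on $\overline D$. The K\"ahler form $\chi=a\beta+t\omega'+\eps\omega_Y$ has volume at least $ca^nt^n$, where $c>0$ because $\int_Y\beta^n\wedge\omega'^n>0$.

Choose a smooth positive probability measure $dm$ on $Y$ with $dm\geq C^{-1}F\,\tV$ on $\overline D$, whose density has $L^2$-norm at most $C$. By Yau's theorem, there is $\psi'$ with $\sup\psi'=0$ such that the volume form of $\chi+\ddc\psi'$ is a constant multiple of $dm$. Fix $a$ with $ca^n\geq C$. Then $\psi'$ is uniformly bounded, and we take $\psi=\psi'+a\log(1+|b|^2)$.
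\end{proof}

\section{A priori estimates}\label{sec:estimates}

In this section, we prove interior estimates for solutions whose potential is close to $K$. A solution of \eqref{eq:MA} defined near $M_8$ is called \emph{normalized} if
\[
t\leq\delta_0\qquad\text{and}\qquad|\varphi-K|\leq\delta_0\text{ on }M_8.
\]
The constant $\delta_0>0$ is fixed by the next lemma.

\subsection{The moment map}

\begin{lemma}\label{lem:mu}
If $\delta_0$ is small enough, then every normalized solution satisfies $|\mu-K|\leq1/4$ on $M_7$.
\end{lemma}

\begin{proof}
Let $x\in M_7$. The function $s\mapsto\varphi(\gamma_sx)$ is within $\delta_0$ of $e^sK(x)$ for $|s|\leq\sqrt{\delta_0}$. Its second derivative is
\begin{equation}\label{eq:convex}
\xi\xi\varphi=|\xi|_\omega^2-t|\xi|_{\omega_0}^2-\eps|\xi|^2_{\tom}\geq-Ct.
\end{equation}
So, up to an error $Ct$, the derivative $\xi\varphi(x)$ lies between the backward and forward difference quotients with step $\sqrt{\delta_0}$. Both quotients equal $K(x)+O(\sqrt{\delta_0})$, and $\mu=\xi\varphi+O(t)$.
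\end{proof}

\begin{proposition}\label{prop:pog}
Every normalized solution satisfies $|\Delta\mu|\leq C$ and $|\partial\mu|^2=|\xi|^2\leq C$ on $M_5$.
\end{proposition}

\begin{proof}
The function $\Delta\mu$ is the divergence of $\xi$ with respect to the volume form. The divergence for $dV$ is $n$. Let $q$ be the divergence for $\tV$, and put $\kappa=dV/(dV+\eps\,\tV)$. Then
\[
\Delta\mu=\kappa n+(1-\kappa)q,\qquad\xi\kappa=\kappa(1-\kappa)(n-q).
\]
Hence $\Delta\mu$ and $\Ric(\xi,\bar\xi)=-\xi\Delta\mu$ are uniformly bounded on $M_7$.

Put $W=|\xi|^2$. At a point where $W>0$, choose a unitary frame with $e_1=\xi/\sqrt W$. In this frame $\nabla\xi$ is the Hermitian matrix $(\mu_{j\bar l})$. Thus
\[
\Delta W=\sum_{j,l}|\mu_{j\bar l}|^2-\Ric(\xi,\bar\xi),\qquad|e_jW|^2=W|\mu_{j\bar1}|^2.
\]
Using $|\mu_{1\bar l}|=|\mu_{l\bar1}|$, we obtain
\begin{equation}\label{eq:pog}
\Delta\log W\geq\frac1W\sum_j\sum_{l\geq2}|\mu_{j\bar l}|^2-\frac CW\geq\sum_{l\geq2}|e_l\log W|^2-\frac CW.
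\end{equation}

If $\eps>0$, let $\zeta=6-\varphi$. If $\eps=0$, let $\zeta=6-\varphi+r\ell$ with $0<r<t$. In both cases $\Delta\zeta\geq-2n$ and $|\xi\zeta|\leq C$ on $M_7$. The set $\{\zeta\geq0\}\cap M_7$ is compact and lies in $\{K<7\}$, and $\omega$ is smooth near it. Consider a point of this set where $\zeta We^{\mu^2/2}$ has a positive maximum. Since $e_l\mu=0$ for $l\geq2$, we have $e_l\log\zeta=-e_l\log W$ there for all $l\geq2$. These terms in $\Delta\log\zeta$ are therefore absorbed by \eqref{eq:pog}. Since $\Delta(\mu^2/2)=W+\mu\Delta\mu$, what remains is
\[
0\geq W-C-\frac CW-\frac{2n}{\zeta}-\frac{|\xi\zeta|^2}{\zeta^2W}.
\]
Multiplying by $\zeta^2W$ gives $(\zeta W)^2\leq C(\zeta W+1)$. Hence $\zeta W\leq C$ on $\{\zeta\geq0\}\cap M_7$. If $\eps=0$, we let $r\to0$. Since $6-\varphi\geq1/2$ on $M_5$, the result follows.
\end{proof}

For $a\in\{2,4\}$, let $U_a=\{\mu<a\}\cap M_{a+1}$. By Lemma~\ref{lem:mu}, we have $U_a\subset M_{a+1/4}$, and $a-\mu\geq3/4$ on $M_{a-1}$. By Proposition~\ref{prop:pog},
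\begin{equation}\label{eq:cutoff}
\Delta\log(a-\mu)\geq-C(a-\mu)^{-2}\qquad\text{on }U_a.
\end{equation}

\subsection{The second order estimate}
The next estimate depends on $t$, but not on $\eps$ or on the constant $C'$ in \eqref{eq:exponent}.

\begin{proposition}\label{prop:C2}
A normalized solution of exponent $N$ satisfies $\tr_{\tom}\omega\leq C(t,N)e^{-A\ell}$ on $M_3$, where $A$ depends only on $N$. On a compact subset of $\{K<3\}\setminus E$, the form $\omega$ is uniformly positive and all derivatives of $\varphi$ are bounded. These bounds depend only on $t$, $N$, the subset and the order of the derivative.
\end{proposition}

\begin{proof}
Write $\omega^{2n}=e^G\tom^{2n}$. Up to an additive constant, $G=\log(dV/\tV+\eps)$, so $\ddc G\geq-C\tom$. The Aubin--Yau inequality (see \cite{Pau}) gives
\[
\Delta\log\tr_{\tom}\omega\geq\frac{\Delta_{\tom}G}{\tr_{\tom}\omega}-C\tr_\omega\tom\geq-C_1\tr_\omega\tom.
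\]
We also have $\Delta(\ell-\varphi/t)\geq\tr_\omega\tom-2n/t$. Take $A=\max(C_1,N)+1$, and consider
\[
Q=\log\tr_{\tom}\omega+A(\ell-\varphi/t)+(4n-2)\log(4-\mu)
\]
on $U_4\setminus E$. It tends to $-\infty$ along $E$ and along $\{\mu=4\}$, so it has a maximum. At the maximum, \eqref{eq:cutoff} gives $\tr_\omega\tom\leq C(t,N)(4-\mu)^{-2}$. Since $\tr_{\tom}\omega\leq Ce^G(\tr_\omega\tom)^{2n-1}$, we get $Q\leq C(t,N)$. This proves the first statement. Away from $E$, the equation then bounds $\omega$ from below. The higher estimates follow from the complex Evans--Krylov theorem \cite{Wan} and Schauder theory.
\end{proof}

\subsection{A mean value inequality}
The next estimate is uniform in $t$.

\begin{proposition}\label{prop:MV}
Consider a normalized solution with $\eps=0$, and let $a\in\{2,4\}$ and $\Lambda\geq1$. Let $f$ be smooth on $M_{a+1}\setminus E$, with $f\leq C'(1-\ell)$ for some $C'$. If
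\[
\Delta f\geq-\Lambda\qquad\text{and}\qquad\int_{M_{a+1}}e^f\,dV\leq\Lambda,
\]
then $f\leq C(1+\log\Lambda)$ on $M_{a-1}$, where $C$ does not depend on $C'$.
\end{proposition}

\begin{proof}
Put $F_\infty=\Lambda^{-1/2}e^{f/2}$. Choose continuous functions $F_i\geq0$ with compact support in $\{K<a+1\}\setminus E$ that increase to $F_\infty$, and let $\eps_i\to0$. Lemma~\ref{lem:barrier}, applied to $F_i\,dV/\tV$ and $\eps_i$, gives uniformly bounded functions $\psi_i$. By the arithmetic-geometric mean inequality,
\[
\Delta(\psi_i-\varphi)\geq2nF_i^{1/2n}-2n-\eps_i\tr_\omega\tom.
\]
A subsequence of the $\psi_i$ converges in $L^1$ to a bounded quasi-plurisubharmonic function $\psi$. The function $g=\psi-\varphi$ satisfies $|g|\leq C_2$ for a uniform constant $C_2$, and $\Delta g\geq2nF_\infty^{1/2n}-2n$ as distributions.

On $U_a\setminus E$, let $Q=f+8n\log(a-\mu)$. By \eqref{eq:cutoff},
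\[
\Delta(Q+g)\geq\bigl(2n\Lambda^{-1/4n}e^{Q/4n}-C\bigr)(a-\mu)^{-2}-\Lambda-2n.
\]
Since $a-\mu\leq5$, the right side is positive wherever $Q>C_3$, for a constant $C_3=C(1+\log\Lambda)$. Define
\[
u=\max(Q+g-C_3-C_2-1,\,0),
\]
and extend it by zero outside $U_a$. It vanishes wherever $Q<C_3+1$, and in particular near $\{\mu=a\}\setminus E$. Hence $u$ is subharmonic on $\{K<8\}\setminus E$. It vanishes outside $M_5$ and is at most a constant times $1-\ell$. By Lemma~\ref{lem:removable} in the Appendix, $u$ is harmonic. But $\Delta u>0$ on the open set $\{u>0\}$, so $u=0$. Thus $Q\leq C_3+2C_2+1$, and the proposition follows.
\end{proof}

\section{Almost hyperk\"ahler solutions}\label{sec:dirichlet}

In this section, we construct normalized solutions with $t\to0$ and show that they satisfy $h\to1$.

\subsection{The Dirichlet problem}

\begin{proposition}\label{prop:dirichlet}
There are normalized solutions $\varphi_j$ with $\eps=0$, parameters $t_j=4^{-m_j}\to0$ and a common exponent, such that $\varphi_j\to K$ uniformly on $M_8$.
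\end{proposition}

\begin{proof}
Fix a small $\delta>0$. We first construct a subsolution of \eqref{eq:MA} on $\overline D$ that is close to $K$. Choose $\kappa\in(0,\delta)$ with $(1-\kappa)^{2n}(1+\delta/2)^n>1$. The preimage of $\{P=0\}$ has measure zero. So there are a compact set $S\subset B^\circ$ and a continuous function $F\geq0$ such that $\int_DF^2\,\tV\leq1$ and $F\geq2\kappa^{-2n}$ on $\overline D\setminus\pi^{-1}(S)$. Let $\chi\colon B\to[0,1]$ be a smooth function with compact support in $B^\circ$ that equals $1$ near $S$. Mollifying $K$ gives a smooth plurisubharmonic function $K'$ on $B$ such that $|K'-K|\leq\delta$ on $\overline D$ and $\ddc K'\geq(1-\delta/4)\ddc K$ on the support of $\chi$.

Let $t$ be small in terms of these choices, and let $0<\eps\leq t^2$. Put $w'=(1+\delta)K'+t\chi\rho$. The form $\omega_0+\ddc(\chi\rho)$ is positive on the fibers over the support of $\chi$. It follows that $t\omega_0+\eps\tom+\ddc w'$ is K\"ahler on $\overline D$. Over $S$, it dominates $t\omega_\flat+(1+\delta/2)\ddc K$. Let $\psi$ be the function given by Lemma~\ref{lem:barrier} for $F$, and put
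\[
w=(1-\kappa)w'+\kappa\psi.
\]
Then $|w-K|\leq C\delta$ and
\[
(t\omega_0+\eps\tom+\ddc w)^{[2n]}\geq t^n(dV+\eps\,\tV).
\]
Indeed, this inequality holds over $S$ by Lemma~\ref{lem:model} and the choice of $\kappa$, and elsewhere by the choice of $F$. Since $\det^{1/2n}$ is concave, we may average $w$ over $S^1$. Let $\varphi$ be the solution of \eqref{eq:MA} on $\overline D$ with boundary values $w$. It is invariant by uniqueness, and $\varphi\geq K-C\delta$.

Next, we bound $\varphi$ from above. Since $\Delta_{\tom}\varphi\geq-C$, we have $\varphi\leq C_0$ for a uniform constant $C_0$. On the compact set $D'=\overline D\cap\{|P|\geq e^{-C_0/\delta}\}$, consider
\[
f=\varphi-(1-\delta)K-t\rho+\delta\log|P|.
\]
If $t$ is small enough that $t|\rho|\leq\delta$ on $D'$, then $f\leq C\delta$ on $\partial D'$. At an interior maximum of $f$, we would have
\[
0<\omega\leq t\omega_\flat+\eps\tom+(1-\delta)\ddc K.
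\]
For small $t$, this contradicts \eqref{eq:MA} and Lemma~\ref{lem:model}, because $\eps\leq t^2$. Hence $\varphi\leq K+C\delta-\delta\log|P|$ on $D'$.

Now let $\delta\to0$. For each $\delta$, take a sufficiently small $t$ that is a power of $1/4$, and any $\eps\in(0,t^2]$. The functions $\varphi$ are uniformly bounded and converge to $K$ almost everywhere. As $K$ is continuous, Hartogs' lemma and the lower bound show that they converge uniformly on $M_8$. The convergence is uniform in $\eps$, since the choice of $\eps$ was arbitrary. In particular, these solutions are eventually normalized.

For fixed $\delta$ and $t$, Proposition~\ref{prop:C2} lets us pass to a subsequential limit as $\eps\to0$. We obtain solutions with $\eps=0$ on $\{K<3\}$. They converge uniformly to $K$ as $\delta\to0$, and they satisfy \eqref{eq:exponent} there with a common exponent. Rescaling by $s=\log4$ completes the proof.
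\end{proof}

\subsection{The norm of the symplectic form}

\begin{lemma}\label{lem:semiflat}
Let $t_j\to0$, and let $\varphi_j$ solve \eqref{eq:MA} with $\eps=0$ over an open set $U\subset B^\circ$. Suppose that $\varphi_j\to K$ locally uniformly. Then the eigenvalues of $\omega_j$ relative to $\eta_j=t_j\omega_\flat+\ddc K$ tend to $1$ in $L^1(dV)$ over every compact subset of $U$.
\end{lemma}

\begin{proof}
Let $\nu_1,\dots,\nu_{2n}$ be the eigenvalues, and let $\chi\geq0$ be a test function on $U$. Since $\pm\ddc\chi\leq C_\chi\eta_j$, we have
\[
\int\chi\,(\omega_j-\eta_j)\wedge\eta_j^{2n-1}=\int(\varphi_j-K-t_j\rho)\,\ddc\chi\wedge\eta_j^{2n-1}=o(t_j^n).
\]
By Lemma~\ref{lem:model}, $\sum_l\log\nu_l=O(t_j)$. Therefore
\[
\int\chi\sum_l(\nu_l-1-\log\nu_l)\,dV\longrightarrow0.
\]
The lemma follows, because $\nu-1-\log\nu\geq c\min(|\nu-1|,|\nu-1|^2)$ for some $c>0$.
\end{proof}

\begin{proposition}\label{prop:h}
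The solutions in Proposition~\ref{prop:dirichlet} satisfy $h_j\to1$ uniformly on $M_1$.
\end{proposition}

\begin{proof}
We first bound $h=h_j$ in $L^1$. The form $\Theta=\Omega\wedge\bar\Omega$ is smooth, closed and positive on $\tM$, and $h\,dV$ is a constant multiple of $t^{1-n}\Theta\wedge\omega^{2n-2}$. Let $\beta=\ddc|b|^2$. Let $T$ be a closed positive current of bidimension $(1,1)$, and let $R<R'<8$. Integration by parts against a cutoff function on $B$ gives
\[
\int_{M_R}T\wedge\omega\leq C(R,R')\int_{M_{R'}}T\wedge(t\omega_0+\beta),
\]
because $\varphi$ is uniformly bounded. Here the products are those of Bedford and Taylor. Applying this $2n-2$ times, we get
\[
\int_{M_5}\Theta\wedge\omega^{2n-2}\leq C\int_{M_7}\Theta\wedge(t\omega_0+\beta)^{2n-2}\leq Ct^{n-1}.
\]
The last inequality holds because the general fiber is Lagrangian, so that $\Theta\wedge\beta^n=0$. Thus $\int_{M_5}h\,dV\leq C$.

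By \eqref{eq:exponent} and \eqref{eq:MA}, the form $\omega$ dominates a positive multiple of $e^{N'\ell}\tom$ for some $N'$. Hence $\log h\leq C'(1-\ell)$ for some $C'$. By \eqref{eq:bochner} and Proposition~\ref{prop:MV} with $a=4$, we obtain $h_j\leq C$ on $M_3$.

By Lemmas~\ref{lem:model} and~\ref{lem:semiflat}, $h_j\to1$ in measure on $M_3$. So, for every fixed $N\geq1$, the integral $\int_{M_3}h_j^N\,dV$ tends to $\vol(M_3)$. Proposition~\ref{prop:MV} with $a=2$ and $f=N\log h_j$ gives $\log h_j\leq C/N$ on $M_1$ for large $j$. Since $N$ is arbitrary and $h_j\geq1$, we are done.
\end{proof}

\section{Changing the scale}\label{sec:scale}

In this section, we prove a converse to Proposition~\ref{prop:h}: a normalized solution that is almost hyperk\"ahler must have a potential very close to $K$.

\begin{proposition}\label{prop:improve}
Let $\varphi_j$ be normalized solutions with $\eps=0$ and $t_j\to0$. If $h_j\to1$ uniformly on $M_8$, then $\osc_{M_2}(\varphi_j-K)\to0$.
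\end{proposition}

\begin{proof}
It suffices to prove this for a subsequence. We may assume that $\varphi_j$ converges in $L^1$ on $\{K<8\}$ to a bounded plurisubharmonic function. The limit is constant on each torus $Z_b$. So it is the pullback of a bounded plurisubharmonic function $u$ on $\{K<8\}\subset B$.

We first show that the convergence is uniform on $M_3$. Let $u_r$ be the standard mollifications of $u$, which decrease to $u$ as $r\to0$. Fix $N\geq1$, and choose $r$ such that
\[
\int_{M_5}e^{N(u_r-u)}\,dV\leq2\vol(M_5).
\]
The bounded function $f=N(u_r-\varphi_j)$ satisfies $\Delta f\geq-2nN$. For large $j$, it also satisfies $\int_{M_5}e^f\,dV\leq3\vol(M_5)$. Proposition~\ref{prop:MV} and Hartogs' lemma give, for large $j$,
\[
u_r-\frac{C(1+\log N)}N\leq\varphi_j\leq u_r+\frac1N\qquad\text{on }M_3.
\]
Since $N$ is arbitrary, $u$ is continuous and $\varphi_j\to u$ uniformly on $\{K<3\}$.

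We now identify $u$. Fix $b\in B^\circ$ with $K(b)<3$. For $s\leq0$, let $m_j(s)$ be the average of $\mu_j$ over $Z_{\gamma_sb}$ with respect to $\omega_j^n$. Let $\xi^H$ be the component of $\xi$ that is $\omega_j$-orthogonal to the fibers. Since $\omega_j$ is closed, transport along the real part of $\xi^H$ preserves its restrictions to the fibers. Also $\xi^H\mu_j=|\xi^H|^2$. Therefore $m_j'(s)$ is the average of $|\xi^H|^2$ over $Z_{\gamma_sb}$.

If $v$ is tangent to a fiber $Z$, then $\iota_v\Omega$ vanishes on $TZ$. So the singular values of the pairing $\Omega\colon TZ\times TZ^\perp\to\C$ lie between $\min\sigma_i$ and $\max\sigma_i$. Since $\theta|_Z=\Omega(\xi^H,\cdot)|_Z$ and $h_j\to1$, it follows that
\[
|\xi^H|^2=(1+o(1))\,t_j\,\bigl|\theta|_Z\bigr|^2_{\omega_j}
\]
uniformly. The form $\omega_j/t_j$ restricts to the class of $\omega_0$ on $Z$. So the average of $t_j|\theta|_Z|^2_{\omega_j}$ over $Z$ is exactly $K$. We conclude that
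\begin{equation}\label{eq:average}
m_j'(s)=(1+o(1))\,e^sK(b).
\end{equation}

By \eqref{eq:convex}, the function $y(s)=u(\gamma_sb)$ is convex. Suppose that it is differentiable at some $s<0$. Then \eqref{eq:convex} and the uniform convergence of $\varphi_j$ show that $\mu_j\to y'(s)$ uniformly on $Z_{\gamma_sb}$. By \eqref{eq:average}, the difference $y'(s)-e^sK(b)$ is almost everywhere equal to a constant. This constant is zero, because $y$ is bounded as $s\to-\infty$. Hence $u-K$ is constant along $\gamma_sb$, and letting $s\to-\infty$ gives $u(b)-K(b)=u(0)$. By continuity, $u=K+u(0)$ on $\{K<3\}$.
\end{proof}

\section{The hyperk\"ahler metric}\label{sec:proofs}

We can now prove the main results. All solutions in this section have $\eps=0$, and we allow the addition of a constant when we call a potential normalized.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:improve}, there is $t_*=4^{-m_*}$ such that every normalized solution with $t\leq t_*$ and $\sup_{M_8}h\leq1+t_*$ satisfies
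\[
\osc_{M_2}(\varphi-K)\leq\delta_0/8.
\]
By \eqref{eq:osc}, after decreasing $t_*$, the rescaling $\varphi^{\log4}$ of such a solution is again normalized.

Let $\varphi_j$ be the solutions of Proposition~\ref{prop:dirichlet}. For $0\leq m\leq m_j$, let $\varphi_{j,m}$ be the rescaling of $\varphi_j$ with parameter $t=4^{-m}$. If $m\leq m_j-2$, the corresponding map $\gamma_{-s}$ sends $M_8$ into $M_1$. So by Proposition~\ref{prop:h}, for large $j$, all these rescalings satisfy $h\leq1+t_*$ on $M_8$. For large $j$, the solution $\varphi_{j,m_j-2}$ is normalized, since $\varphi_j\to K$. By downward induction on $m$,
\[
\varphi_{j,m}\text{ is normalized for all }m_*\leq m\leq m_j-2.
\]

These solutions have a common exponent. For each fixed $m\geq m_*$, Proposition~\ref{prop:C2} therefore gives estimates for $\varphi_{j,m}$ on $\{K<3\}\setminus E$ that do not depend on $j$. By \eqref{eq:rescale}, they are estimates for $\varphi_{j,0}$ on $\{K<3\cdot4^m\}\setminus E$. After adding constants, a diagonal subsequence of the $\varphi_{j,0}$ converges smoothly on $M_\reg$ to an invariant function $\varphi$ that is locally bounded on $M$. The form $\omega_1=\omega_0+\ddc\varphi$ is K\"ahler, and $\omega_1^{[2n]}=dV$. By Proposition~\ref{prop:h}, it satisfies $h=1$ everywhere.

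Thus all the $\sigma_i$ equal $1$, and $\Omega$ is parallel by \eqref{eq:bochner}. At each point there is a coframe with
\[
\omega_1=i\sum_ldz_l\wedge d\bar z_l,\qquad\Omega=\sum_idz_{2i-1}\wedge dz_{2i}.
\]
Hence $\omega_1$ and $\omega_2+i\omega_3=2\Omega$ form a hyperk\"ahler structure.

For every $m\geq m_*$, the rescaling of $\varphi$ with parameter $4^{-m}$ is a normalized solution. Here \eqref{eq:exponent} follows from the bound of Proposition~\ref{prop:C2} for $m+1$. Lemma~\ref{lem:mu} and Proposition~\ref{prop:pog} give
\[
|\mu-K|\leq4^{m-1},\qquad|\xi|^2\leq C4^m\qquad\text{on }M_{5\cdot4^m}.
\]
It follows that, for a large constant $C_4$, the function $\mu+C_4$ is comparable to $1+K$, and $|d\mu|^2\leq C(1+K)$. So $\sqrt{\mu+C_4}$ has bounded gradient. Hence $K$ is bounded on every bounded subset of $M_\reg$. Since $K$ is proper on $M$, such a subset is relatively compact.
\end{proof}

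\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
The gradient bound was just proved. Let $\varphi_t$ be the rescaling of $\varphi$ with parameter $t$. Since $h=1$, Proposition~\ref{prop:improve} shows that $\osc_{M_2}(\varphi_t-K)\to0$ along $t=4^{-m}$. Rescaling by bounded amounts, we see that after adding constants, $\varphi_t\to K$ uniformly on every compact set as $t\to0$. Statement (2) now follows from Lemma~\ref{lem:semiflat}. The proof of Lemma~\ref{lem:mu} shows that $t\,\mu\circ\gamma_{-\log t}\to K$ uniformly on $\{K=1\}$, which gives (1).

The circle action preserves $\omega_1$ and rotates $\omega_2+i\omega_3$. By \cite[\S3]{HKLR}, a constant multiple of $\mu$ is a K\"ahler potential for $\omega_2$. The constant is positive because $\Delta\mu=n$. If $M$ is smooth, then $\mu$ is a strictly plurisubharmonic exhaustion function for this complex structure, and (3) follows from Grauert's theorem.
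\end{proof}

\section{Appendix}

In this section, we prove the lemma used in Proposition~\ref{prop:MV}. It says that a subharmonic function with logarithmic growth has no flux through the singular set.

\begin{lemma}\label{lem:removable}
Let $\omega$ be a normalized solution with $\eps=0$. Let $u\geq0$ be subharmonic on $\{K<8\}\setminus E$. If $u$ vanishes outside $M_5$ and $u\leq C'(1-\ell)$, then $u$ is harmonic.
\end{lemma}

\begin{proof}
Let $T=(t\omega_0+\ddc\varphi)^{2n-1}$ be the Bedford--Taylor product on $\{K<8\}\subset\tM$. We must show that the positive measure $\ddc u\wedge T$ on the complement of $E$ has mass zero. This is clear if $E$ is empty, since $u$ then has compact support.

In general, fix a smooth convex function $\chi$ with $\chi(x)=0$ for $x\leq-1$ and $\chi(x)=x$ for $x\geq1$. The smooth functions $\ell_L=\chi(\ell+L)-L$ decrease to $\ell$ as $L\to\infty$, and $\beta_L=\omega_0+\ddc\ell_L\geq0$. Monge--Amp\`ere products are symmetric and continuous along decreasing sequences when only one potential is unbounded and its poles lie on a divisor \cite[Chapter III, \S4]{Dem}. Hence
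\[
\beta_L\wedge T\longrightarrow\tom\wedge T+2\pi c\,[E]\wedge T.
\]

We claim that $[E]\wedge T=0$. On a component $E'$ of $E$, this measure is a multiple of the Monge--Amp\`ere measure of the restriction of $t\omega_0+\ddc\varphi$, which charges no proper analytic subset. The local potentials of this current are plurisubharmonic, so they are constant on the compact connected fibers of $p$. Near a general point of $E'$, they are therefore pulled back from $p(E')$. Since $M$ is normal, $\dim p(E')\leq2n-2$, and the claim follows.

The measure $\tom\wedge T$ does not charge $E$. The compact sets $M_5\cap\{\ell\leq1-L\}$ decrease to $M_5\cap E$, so the weak convergence above gives
\begin{equation}\label{eq:flux}
\int_{M_5\cap\{\ell\leq1-L\}}\beta_{2L}\wedge T\longrightarrow0.
\end{equation}
Now let $\zeta_L=1-(\ell_L-\ell_{2L})/L$. This function takes values in $[0,1]$. It equals $1$ where $\ell\geq1-L$ and vanishes where $\ell\leq-1-2L$. Moreover, $\ddc\zeta_L\leq\beta_{2L}/L$. Therefore
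\[
\int\zeta_L\,\ddc u\wedge T=\int u\,\ddc\zeta_L\wedge T\leq\frac{C'(2+2L)}L\int_{M_5\cap\{\ell\leq1-L\}}\beta_{2L}\wedge T.
\]
The right side tends to zero by \eqref{eq:flux}. Since $\zeta_L\to1$ outside $E$, we conclude that $\Delta u=0$.
\end{proof}

\end{document}
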